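# Necklaces of Lassos and Automorphisms of Aspherical 4-Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $k$-parameter families $F(k,m)$ of bundles with fibre $S^1\times D^3$ from $k$ lassos that link one another in a cycle. We detect them with characteristic classes of topological bundles, built from configurations of points indexed by arc systems on a planar surface. In Section 6 we deduce that every homotopy group of the homeomorphism and diffeomorphism groups of a compact orientable aspherical 4-manifold has infinite rank, provided the fundamental group has a malnormal infinite cyclic subgroup. This covers $S^1\times D^3$ and all closed orientable negatively curved 4-manifolds. The space of 2-knots in $S^4$ has homotopy groups of infinite rank in every positive degree. These results extend work of Budney–Gabai, Watanabe and Niu on $\pi_0$.

**Contents.** 1 Introduction · 2 Background · 3 Construction of $F(k,m)$ · 4 $F(k,m)$ is Spherical · 5 Characteristic Classes via Relations among Configurations · 6 Showing $F(k,m)$ is Nontrivial · 7 Future Goals

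## 1 Introduction

Throughout, $M$ is a compact, connected, oriented, aspherical topological 4-manifold, possibly with boundary, and $\pi=\pi_1M$. We write $U=S^1\times D^3$. Homology and cohomology are rational unless we say otherwise.

We study the groups $\mathsf{Homeo}_\partial(M)$ and, for smooth $M$, $\mathsf{Diff}_\partial(M)$ of automorphisms that fix the boundary.

**Definition 1.0.1.** A group has *infinite rank* if it contains a free abelian group on infinitely many generators.

**Definition 1.0.2.** A subgroup $C\le\pi$ is *malnormal* if $\gamma C\gamma^{-1}\cap C=1$ for all $\gamma\notin C$.

Budney and Gabai [BG1], and independently Watanabe [W3], showed that $\pi_0\mathsf{Diff}_\partial(U)$ has infinite rank. Budney and Gabai [BG2] extended this to homeomorphisms and to hyperbolic 4-manifolds. Lin, Xie and Zhang [LXZ] treated many manifolds with 1-handles, and Niu [Ni] recently treated all closed oriented negatively curved 4-manifolds. These theorems concern $\pi_0$.

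Less is known in higher degrees. Watanabe's graph classes in $\pi_j\mathsf{Diff}_\partial(D^4)$ [W1, W2] give finite lower bounds on the rank, and they are topologically trivial. Gauge theory gives infinite rank in higher degrees for certain simply connected manifolds (see [Kn]). To our knowledge it has been open, for each $j\ge1$, whether $\pi_j\mathsf{Diff}_\partial(U)$ is finitely generated, and likewise for closed hyperbolic 4-manifolds. We settle all degrees at once, in both categories.

**Theorem 1.0.3.** *Suppose $g\in\pi$ generates a malnormal infinite cyclic subgroup, and let $U$ be embedded in the interior of $M$ with core representing $g$. For every $j\ge0$, the image of*
$$\pi_j\mathsf{Diff}_\partial(U)\longrightarrow\pi_j\mathsf{Homeo}_\partial(M)$$
*has infinite rank. Hence $\pi_j\mathsf{Homeo}_\partial(M)$ has infinite rank, and so does $\pi_j\mathsf{Diff}_\partial(M)$ for any smooth structure on $M$.*

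An embedding of $U$ always exists, since a punctured 4-manifold is smoothable [FQ, §8.2]. Maximal cyclic subgroups of torsion-free word-hyperbolic groups are malnormal. So the theorem applies to $U$ itself, to 1-handlebodies of positive genus, and to closed orientable manifolds of negative curvature. By [DGO] it also applies whenever $\pi$ is acylindrically hyperbolic.

Irikura [Ir] recently showed that spaces of long knots of codimension two in $\mathbb R^d$, for odd $d\ge5$, have infinite-dimensional rational homotopy in infinitely many degrees. In dimension four we obtain every degree.

**Theorem 1.0.4.** *For every $j\ge1$, the groups $\pi_j\mathsf{Emb}_\partial(D^2,D^4)$ and $\pi_j\mathsf{Emb}(S^2,S^4)$, based at the unknot, have infinite rank.*

Our plan comes from the thesis of Sridhar-Shapiro [SS] on spaces of arcs. There, lassos with disjoint supports run in independent directions, and null homotopies of the faces close the resulting cube up to a sphere. The sphere is then tested on configuration spaces, modulo the relations that come from collisions of points. We apply this plan to automorphism groups, though we use none of the theorems of [SS]. Section 3 builds a torus of $k$ lassos, and Section 4 shows that its faces are trivial. Section 5 constructs classes $\kappa_m$ that respect the collision relations, and Section 6 evaluates them.

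Several other ideas are borrowed.

- The modifications in Section 3 are versions of Watanabe's graph surgery [W1, W2], and are close to barbells [BG1] and graspers [K2].
- The classes $\kappa_m$ are modelled on Kontsevich's [Ko], and on the equivariant theta invariants of Lescop [Le] and Watanabe [W3].
- The gluing of surfaces in Section 5 resembles the formalism of [CFL].
- The localization in Section 6 follows the strategy of Kuperberg and Thurston [KT].

The main new step is to use only planar graphs in which every embedded cycle is essential in $M$. Then no cycle can collapse to a point, so we need neither a framing nor a smooth structure. Nonvanishing reduces to the count of a single term.

## 2 Background

### 2.1 Forms on topological spaces

All spaces that carry forms will be metrizable, locally compact and locally contractible. Let $\mathcal A$ be the sheaf associated with Sullivan's presheaf of rational polynomial forms on singular simplices [FHT, §10]. A section is a polynomial form on the simplices that are small for some open cover, taken up to refinement.

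Polynomial forms extend from simplicial subsets, and passing to small simplices does not change cohomology. So, as for singular cochains [Br], $\mathcal A$ is a flabby resolution of $\mathbb Q$. We use these consequences.

- $\mathcal A(X)$ is a graded commutative differential algebra, natural for continuous maps, and it computes $H^*(X)$.
- Forms supported in a closed set $K$ compute $H^*(X,X\setminus K)$. Compactly supported forms compute $H_c^*(X)$.
- Germs along a closed, locally contractible subset $K$ compute $H^*(K)$.
- Forms can be integrated over sufficiently fine singular chains, and Stokes' formula holds.
- Given a covering $X'\to X$, a form whose support is proper over $X$ can be summed over the sheets.

### 2.2 Arc systems

Fix $k\ge1$ for the rest of the paper, and put $n=k+2$. Let $\Sigma$ be an oriented sphere with $n$ holes and boundary circles $\partial_1,\dots,\partial_n$. A *symmetry* of $\Sigma$ is an orientation-preserving homeomorphism that takes each $\partial_i$ to itself.

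**Definition 2.2.1.** An *arc system* $\sigma$ is a possibly empty set of disjoint proper arcs in $\Sigma$, with none parallel to the boundary and no two parallel. Deleting an open band around each arc leaves a surface $\Sigma_\sigma$, whose components are the *regions*. The two sides of a band are *legs*. We write $R(\sigma)$ and $L(\sigma)$ for the sets of regions and legs. The system is *filling* if all regions are discs.

There are finitely many arc systems up to symmetry. A disc region has at least three legs. A maximal system, or *triangulation*, has $3k$ arcs, and its dual graph is trivalent with $2k$ vertices. A filling system with $3k-c$ arcs has $2k-c$ regions.

In the arc complex, the open simplices of the filling systems form a manifold. It is equivariantly homeomorphic to the product of Teichmüller space and an open simplex [Ha, Pe]. The pure mapping class group preserves its orientation, and acts freely because it is torsion-free in genus zero. This gives the following.

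**Proposition 2.2.2.** *A symmetry that preserves a filling system fixes each of its legs. The arcs of each triangulation can be ordered, up to even permutations and compatibly with symmetries, so that the two triangulations containing a filling system with $3k-1$ arcs induce opposite orientations on it.*

We also fix the integers
$$a_i=(2n)^{i-1}\quad(1\le i<n),\qquad a_n=-(a_1+\dots+a_{n-1}).$$
No nonempty proper subset of them has sum zero.

### 2.3 Loops of arcs

Let $\alpha$ be a neat arc with exterior $V$ in a compact smooth 4-manifold $Q$. A loop of arcs based at $\alpha$ sweeps out an element of $\pi_2Q$. By general position every element arises in this way.

If $Q$ is parallelizable, the loop can be framed. A framing is unique up to homotopy when it exists, because $\pi_2SO(3)=0$. Isotopy extension turns a framed loop into an element of $\pi_0\mathsf{Diff}_\partial(V)$.

**Theorem 2.3.1** (Dax; see [Ga, K1]). *If $Q$ is simply connected, then $\pi_1\mathsf{Emb}_\partial(I,Q)\to\pi_2Q$ is an isomorphism.*

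### 2.4 Reduction to closed manifolds

**Lemma 2.4.1.** *Let $C=\langle g\rangle\le\pi$ be malnormal and infinite cyclic. Then $M$ embeds in a closed oriented aspherical 4-manifold $M'$ so that $\pi$ injects in $\pi_1M'$ and $C$ is malnormal there.*

*Proof.* Suppose $\partial M\ne\emptyset$, and choose a flag triangulation of it. Davis's reflection group trick [Da, §11.1], applied with the commutator subgroup of the reflection group, gives a closed oriented aspherical $M'\supset M$ with
$$\pi\le\pi_1M'\le\widetilde W\rtimes\pi .$$
Here $\widetilde W$ is the right-angled Coxeter group of the lifted triangulation of $\partial\widetilde M$, and $\pi$ permutes its generators freely.

Suppose $w\gamma$ conjugates $g^a$ to $g^b$, where $a\neq0$, $w\in\widetilde W$ and $\gamma\in\pi$. Projecting to $\pi$ gives $\gamma\in C$ and $a=b$. So $g^a$ fixes $w$, and preserves the finite set of generators in a reduced word for $w$. All orbits of $g^a$ are infinite, so $w=1$. ∎

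Homeomorphisms of $M$ extend to $M'$ by the identity. It therefore suffices to prove Theorem 1.0.3 for closed manifolds, and **we assume $M$ is closed until Section 6.4**.

Then $\pi$ has trivial centre. Indeed, a nontrivial central element would lie in $C$, and malnormality would force $\pi=C$. Hence the identity component of $\mathsf{Map}(M,M)$ is weakly contractible.

Let $\mathcal G\subset\mathsf{Homeo}(M)$ be the group of homeomorphisms homotopic to the identity. Since $\pi_1(M\setminus U)\to\pi$ is onto, a self-map of $M$ that is the identity outside $U$ is homotopic to the identity. In particular $\mathsf{Diff}_\partial(U)\subset\mathcal G$.

## 3 Construction of $F(k,m)$

### 3.1 Two kinds of block

We use two manifolds $Q$.

- **Type I.** $Q\simeq S^1\vee S^1$ is the exterior in $D^4$ of two standard 2-discs, with meridians $x,y$.
- **Type II.** $Q\simeq S^1\vee S^2$ is the exterior of a standard 2-disc and a standard arc, with meridians $z,S'$.

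In each case let $\alpha\subset Q$ be a boundary-parallel arc, with meridian sphere $S$ and exterior $V$. We call $V$ a *block*. It is a regular neighbourhood of the wedge of its three meridians, which we call *leaves*. The parallelism of $\alpha$ gives a proper disc $D_\alpha\subset V$ that meets $S$ once and misses the other leaves.

**Definition 3.1.1.** For each block we define a bundle $V'\to B_V$ with boundary $B_V\times\partial V$ and base fibre $V$.

- In type I, $B_V=\{0,1\}$ and $V'=V_0\sqcup V_1$. Here $V_0=V$, and $V_1$ is the exterior of an arc $\alpha^*\subset Q$ that differs from $\alpha$ by the commutator $[x,y]\in\pi_1Q$. A framing of $\alpha^*$ identifies $\partial V_1$ with $\partial V$.
- In type II, $B_V=S^1$. Choose a framed loop of arcs that sweeps out $(z-1)S'\in\pi_2Q$. For example, lasso $S'$ after passing around $z$, then lasso it directly with the opposite sign. Let $\varphi\in\mathsf{Diff}_\partial(V)$ be the resulting diffeomorphism, and let $V'$ be its mapping torus.

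Let $\widehat V\supset V$ be obtained from $V'$ by collapsing $B_V\times\partial V$ to $\partial V$. Put $[B_V]=[1]-[0]$ in type I and $[B_V]=[S^1]$ in type II. This determines a fundamental class $[\widehat V]$, of degree 4 in type I and degree 5 in type II.

**Lemma 3.1.2.** *Attach a 2-handle to a block of type II along a parallel of $z$ in $\partial V\cap\partial Q$, with any framing. Then $\varphi$ becomes isotopic to the identity rel boundary.*

*Proof.* The handle makes $Q$ simply connected and kills $(z-1)S'$. By Theorem 2.3.1 the loop of arcs becomes null homotopic, and so does the framed loop. ∎

### 3.2 The homology of a block

Put $H=H_*(\partial V)$ and $\Lambda=\ker(H\to H_*V)$.

**Lemma 3.2.1.** *The map $H_*(B_V)\otimes H\to H_*(V')$ is onto, with kernel $H_*(B_V)\otimes\Lambda$. The map $H_*(V)\to H_*(\widehat V)$ is injective, and $H^q(\widehat V,V)=0$ for $q<2$.*

*Proof.* By Alexander duality, the reduced homology of each fibre has the meridians as a basis, and these lie in $\partial V$. This gives surjectivity, and shows that $H_*(V')\cong H_*(B_V)\otimes H/\Lambda$. It remains to see that $H_*(B_V)\otimes\Lambda$ maps to zero.

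In type I, $\Lambda$ is spanned in degree 1 by $\partial D_\alpha$. This curve is null homologous in $V_1$, since it maps to a commutator in $Q$. So $V_0$ and $V_1$ have the same kernel in degree 1. In degree 2 the kernel is the annihilator of the kernel in degree 1, and in degree 3 it is spanned by $[\partial V]$.

In type II, let $c$ be a relative cycle in $V$. Then $S^1\times\partial c$ is homologous to $\pm(\varphi(c)-c)\in H_*(V)$. This class can be nonzero only in degree 2. By Lemma 3.1.2 it dies when a 2-handle is attached along $z$. That attachment is injective on $H_2$, so the class is zero.

Injectivity of $H_*(V)\to H_*(\widehat V)$ now follows from the Mayer–Vietoris sequence of $\widehat V=V'\cup_{B_V\times\partial V}\partial V$. Finally, $H^q(\widehat V,V)$ is $H^q(V_1,\partial V)$ in type I and $H^{q-1}(V,\partial V)$ in type II. These vanish for $q<2$ by Lefschetz duality. ∎

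**Lemma 3.2.2.** *Let $\xi_1,\xi_2,\xi_3\in H^*(\widehat V)$ restrict on $V$ to the classes dual to the three leaves. Then $\langle\xi_1\xi_2\xi_3,[\widehat V]\rangle=\pm1$.*

*Proof.* Say $\xi_3$ is dual to $S$, and let $d=2+\dim B_V$ be the degree of $\xi_1\xi_2$. Put $V_*=V_1$ in type I and $V_*=V$ in type II.

On $V_*$ the classes $\xi_1,\xi_2$ are pulled back from $Q$, where their product vanishes. So $\xi_1\xi_2$ lifts to a class
$$u\in H^d(\widehat V,V_*)\cong H^2(V,\partial V).$$
Since $D_\alpha$ is Lefschetz dual to $\xi_3|_V$, the triple product is $\pm u(D_\alpha)$.

The disc $D_\alpha$ in type I, or its track around the mapping torus in type II, is a $d$-cell attached to $V_*$ along a null homologous sphere. In $Q$ its attaching map is $[x,y]$ or $(z-1)S'$, up to orientation and change of base point. These are the attaching maps of the top cells of $S^1\times S^1$ and $S^1\times S^2$. By naturality of cup products, $u(D_\alpha)=\pm1$. ∎

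### 3.3 Defining $F(k,m)$

The *necklace* $\Gamma$ is the graph with vertices $v_j,w_j$ for $j\in\mathbb Z/k$, with one edge from $v_j$ to $w_j$ and two edges from $v_j$ to $w_{j+1}$. Draw it in $S^2$ as a circle in which every second edge is doubled.

It has $n$ faces, bounded by embedded oriented cycles $c_1,\dots,c_n$. Each oriented edge lies in exactly one $c_i$. The cycles $c_1,\dots,c_{n-1}$ form a basis of $H_1(\Gamma;\mathbb Z)$, and $\sum c_i=0$.

For $m\ge1$, embed $\Gamma$ in the interior of $U$ so that $c_i$ winds $ma_i$ times around $S^1$. Replace the middle of each edge by a Hopf link $S^1\sqcup S^2$ in a small ball, and join one component to each end of the edge.

- On the edge $v_jw_j$, join the sphere to $v_j$.
- On the two edges $v_jw_{j+1}$, join the circles to $v_j$.

Keep the joining arcs off the interiors of the discs and balls that span the Hopf links. Thickening gives $2k$ disjoint blocks, of type I at each $v_j$ and type II at each $w_j$. Each block is null homotopic in $U$.

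Put $B=\prod_VB_V=\{0,1\}^k\times T^k$, with class $[B]=\prod_V[B_V]$. Replacing each block $V$ by the fibres of $V'$ gives a bundle over $B$.

Its fibres are copies of $U$. To see this, add to the block $v_j$ a neighbourhood of the ball spanning its sphere leaf. The result is a copy $Q_j$ of $Q$, and the handle $z$ of the block $w_j$ runs through $Q_j$ along $\alpha$. Replacing $V_0$ by $V_1$ gives $Q_j$ again, with the handle now running along $\alpha^*$.

So over $\{s\}\times T^k$ the bundle is defined by $k$ diffeomorphisms $\varphi_1^s,\dots,\varphi_k^s$ of $U$ with disjoint supports. Each $\varphi^s_j$ is a copy of $\varphi$ in the block $w_j$, whose handle has been rerouted if $s_j=1$.

**Definition 3.3.1.** $F(k,m)\colon T^k\to B\mathsf{Diff}_\partial(U)$ classifies this bundle for $s=(1,\dots,1)$.

Thus lasso $j$ travels along the commutator of meridians of the two sphere leaves of lasso $j+1$.

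## 4 $F(k,m)$ is Spherical

For nonempty $J\subset\mathbb Z/k$, let $t(s,J)\in H_{|J|}(B\mathsf{Diff}_\partial(U))$ be the class of the torus defined by the $\varphi_j^s$ with $j\in J$.

**Lemma 4.0.1.** *If some $j\in J$ has $s_j=0$ or $j+1\notin J$, then $t(s,J)=0$.*

*Proof.* Let $O$ be the complement, in the interior of $U$, of the blocks $w_i$ with $i\in J\setminus\{j\}$. It suffices to isotope $\varphi_j^s$ to the identity with compact support in $O$. The torus then factors, up to homotopy, through a torus of lower dimension.

If $s_j=0$, the disc spanning the leaf $z$ of $w_j$ lies in $O$, and Lemma 3.1.2 applies.

Suppose $s_j=1$ and $j+1\notin J$. The discs spanning the leaves $x,y$ of $v_j$ lie in $O$ and miss $w_j$. In a neighbourhood of $Q_j$ and these discs, $\alpha^*$ is homotopic to $\alpha$, and hence isotopic to it. This isotopy returns us to the first case, possibly with a different framing of the handle. Lemma 3.1.2 allows any framing. ∎

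**Proposition 4.0.2.** *The class $[F(k,m)]\in H_k(B\mathsf{Diff}_\partial(U))$ is the image of $[B]$. A nonzero multiple of it is the Hurewicz image of an element of $\pi_{k-1}\mathsf{Diff}_\partial(U)$.*

*Proof.* By Lemma 4.0.1, the components of $B$ with $s\ne(1,\dots,1)$ contribute zero. This is the first claim.

Every nonempty proper subset $J$ contains some $j$ with $j+1\notin J$. So all proper subtori of positive dimension have zero class, and $[F(k,m)]$ is primitive. Juxtaposition in the factor $D^3$ makes $B\mathsf{Diff}_\partial(U)$ a connected homotopy associative H-space. In such a space the primitives are the image of the rational Hurewicz map [MM, Appendix]. ∎

## 5 Characteristic Classes via Relations among Configurations

Fix $m\ge1$. In this section we construct $\kappa_m\in H^k(B\mathcal G)$. Let $\rho\colon\Sigma\to S^1\xrightarrow{g}M$ be a map in which $\partial_i$ has degree $ma_i$. Symmetries of $\Sigma$ preserve its homotopy class.

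### 5.1 Decorated arc systems

**Definition 5.1.1.** A *decoration* of $\sigma$ is a map $\Sigma_\sigma\to M$ that is constant on each leg and freely homotopic to $\rho$ on each region. We identify decorations that differ by a homotopy rel legs, or by a symmetry that is the identity on the bands. Let $X_\sigma$ be the set of decorations.

Recording the positions of the legs makes $X_\sigma$ a covering space of $M^{L(\sigma)}$. The space $X_\emptyset$ is a point. A symmetry taking $\sigma$ to $\sigma'$ gives a homeomorphism $X_\sigma\cong X_{\sigma'}$, which depends only on the induced bijection of legs.

**Lemma 5.1.2.** *On a region that is not a disc, $\rho$ is nontrivial on $\pi_1$. If $\sigma\ne\emptyset$, then $H^q(X_\sigma)=0$ for $q\ge3|\sigma|$.*

*Proof.* Such a region has at least two complementary discs in the sphere, and each of them contains a hole. So each of its boundary curves encloses a nonempty proper subset of the holes. It therefore maps to a nontrivial power of $g$.

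By malnormality, a decoration of such a region has exactly one lift to $\widetilde M/C\simeq S^1$. A decoration of a disc with $r$ legs is a point of $\widetilde M^r/\pi\simeq M$.

Suppose there are $p$ discs, and that the other regions have $\ell$ legs in total. Then $X_\sigma$ covers a space homotopy equivalent to $M^p\times(S^1)^\ell$. Its cohomology vanishes above degree
$$4p+\ell\le\tfrac43(3p+\ell)\le\tfrac83|\sigma|<3|\sigma|.\qquad∎$$

### 5.2 The gluing complex

**Definition 5.2.1.** A *system* is a compact space $Y$ with a map $f\colon Y\to M$ and a closed, reflexive, symmetric relation called *compatibility*. We write $Y^{[L]}\subset Y^L$ for the space of pairwise compatible tuples, and require it to be locally contractible.

The manifolds $M$ and $U$ are systems in which all points are compatible. In a bundle, points will be compatible when they lie in the same fibre.

Let $X_\sigma(Y)\to Y^{[L(\sigma)]}$ be the pullback of $X_\sigma$. Let $P(Y)\to Y^{[2]}$ be the covering of triples $(p,p',\gamma)$, where $\gamma$ is a homotopy class of paths from $f(p)$ to $f(p')$. The triples $(p,p,\text{constant})$ form the *diagonal* $\Delta\subset P(Y)$.

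We call a form on $P(Y)$ a *kernel* if it has compact support and is invariant under reversing triples. Since we work over $\mathbb Q$, we can make forms invariant by averaging, and we will do so without comment.

Let $e\in\sigma$. A path between the two legs of $e$ extends a decoration of $\sigma$ across the band of $e$. Let $X_{\sigma,e}(Y)\to X_\sigma(Y)$ be the covering of those path classes for which the result is a decoration of $\sigma-e$. It maps to both $P(Y)$ and $X_{\sigma-e}(Y)$. For a kernel $\eta$, define
$$\eta_e\colon\mathcal A(X_{\sigma-e}(Y))\to\mathcal A(X_\sigma(Y))$$
by pulling back to $X_{\sigma,e}(Y)$, multiplying by $\eta$, and summing over the sheets.

A decoration of a subsystem restricts to a decoration of $\sigma$. So gluing two bands in either order gives the same sum over pairs of paths, and the operators for different arcs commute in the graded sense.

Give each arc a variable $\theta_e$ of degree $-3$, and let $\theta_\sigma$ be the product of the variables of $\sigma$. Let $\mathcal C(Y)$ be the space of formal sums
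$$\xi=\sum_\sigma\theta_\sigma\xi_\sigma,\qquad\xi_\sigma\in\mathcal A(X_\sigma(Y)),$$
that are invariant under symmetries. This is a finite direct sum, over symmetry classes of systems, of spaces of invariants under finite groups.

For a kernel $\eta$ put $\langle\eta\rangle=\sum_e\theta_e\eta_e$. The $\sigma$-component of $\langle\eta\rangle\xi$ is a finite sum over $e\in\sigma$. These operators are nilpotent, they commute in the graded sense, and $[d,\langle\eta\rangle]=-\langle d\eta\rangle$.

So a closed kernel $\delta$ of degree 4 gives a differential $D_\delta=d+\langle\delta\rangle$. If $\omega$ is a kernel with $d\omega=\delta-\delta'$, then
$$D_\delta\,e^{\langle\omega\rangle}=e^{\langle\omega\rangle}D_{\delta'}.\tag{5.1}$$

Fix a closed kernel $\delta_M$ on $P(M)$ that is supported on $\Delta$ and represents its Thom class. We call such a kernel a *Thom kernel*.

**Proposition 5.2.2.** *For $Y=M$ and $Y=U$, the map $\xi\mapsto\xi_\emptyset$ is an isomorphism $H^0(\mathcal C(Y),D_{\delta_M})\to\mathbb Q$.*

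*Proof.* Filter the kernel of this map by $|\sigma|$. The graded pieces have cohomology $H^q(X_\sigma(Y))$, or its invariant part, in degree $q-3|\sigma|$. For $M$, Lemma 5.1.2 shows that all of it lies in negative degrees. The same holds for $U$, because $X_\sigma(U)$ covers a space homotopy equivalent to a torus of dimension $2|\sigma|$. ∎

Fix a cocycle $\Phi\in\mathcal C^0(M)$ with $\Phi_\emptyset=1$.

### 5.3 Collision relations

For filling $\sigma$, let $\Delta_\sigma\cong Y^{[R(\sigma)]}$ be the closed subspace of $X_\sigma(Y)$ on which all legs of each region lie at one point of $Y$ and the decoration is constant on each region. Let $\mathcal C_{\rm loc}(Y)$ be the quotient of $\mathcal C(Y)$ that keeps only the germs along these subspaces.

**Lemma 5.3.1.** *If a kernel $\eta$ is supported on $\Delta$, then $\langle\eta\rangle$ descends to $\mathcal C_{\rm loc}(Y)$.*

*Proof.* At a point of $\Delta_\sigma$, only the constant path can contribute to the germ of $\eta_e\xi_{\sigma-e}$, and only if the two legs of $e$ coincide.

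If these legs lie on one region, gluing gives an annulus mapped to a point. By Lemma 5.1.2 this is not a decoration, so there is no contribution. Otherwise $\sigma-e$ is filling and the glued point lies in $\Delta_{\sigma-e}$. ∎

Let $\delta$ be a closed kernel of degree 4 supported on $\Delta$. Suppose that $H^q(Y^{[r]})=0$ for $q>4r+k$ and all $r$. A filling system with $3k-c$ arcs then contributes cohomology to $\mathcal C_{\rm loc}(Y)$ only in degrees at most
$$4(2k-c)+k-3(3k-c)=-c.$$
Hence
$$H^0(\mathcal C_{\rm loc}(Y))=\operatorname{coker}\Big(\bigoplus_{|\sigma|=3k-1}H^{9k-4}(Y^{[R(\sigma)]})\longrightarrow\bigoplus_TH^{9k}(Y^{[R(T)]})\Big).\tag{5.2}$$
The sums run over symmetry classes of filling systems $\sigma$ and triangulations $T$. We orient each $\theta_T$ by Proposition 2.2.2. The relations in (5.2) come from collisions of two points.

Now let $Y=E$ be a bundle with fibre $M$ and structure group $\mathcal G$. Assume its base $K$ is a finite complex homotopy equivalent to one of dimension at most $k$. Let $\delta$ represent the fibrewise Thom class of the diagonal. Integration along the fibres identifies each summand in (5.2) with $H^k(K)$.

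The map from the summand of $\sigma$ to that of $T=\sigma\cup e$ is, up to its orientation sign, the Gysin map of the diagonal on which the two regions beside $e$ collide. Gysin maps commute with integration along the fibres. Each $\sigma$ lies in two triangulations, with opposite signs. So summing over triangulations gives a well-defined map
$$\textstyle\int\colon H^0(\mathcal C_{\rm loc}(E))\to H^k(K).$$

### 5.4 Defining $\kappa_m$

For a bundle $E\to K$ as above we make three choices.

1. A map $f\colon E\to M$ that is homotopic to the identity on each fibre. By Section 2.4 it exists and is unique up to homotopy.
2. A fibrewise Thom kernel $\delta_E$. It is unique up to $d\lambda$, where $\lambda$ is a kernel supported on $\Delta$.
3. A kernel $\omega$ with $d\omega=\delta_E-f^*\delta_M$.

To justify (3), note that $P(M)$ is an oriented 8-manifold homotopy equivalent to $M$. So $H_c^q(P(M))\cong H_{8-q}(M)$ vanishes for $q<4$, and is spanned by $\delta_M$ for $q=4$.

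By the Leray spectral sequence, $H_c^3(P(E))=0$, and classes in $H_c^4(P(E))$ are detected on the fibres. There $\delta_E$ and $f^*\delta_M$ are cohomologous. So $\omega$ exists, and it is unique up to $d\eta$ for a kernel $\eta$.

**Definition 5.4.1.** $\kappa_m(E)=\int\big[e^{\langle\omega\rangle}f^*\Phi\big]\in H^k(K)$.

This makes sense because, by (5.1), $e^{\langle\omega\rangle}f^*\Phi$ is a cocycle for $D_{\delta_E}$.

**Proposition 5.4.2.** *The class $\kappa_m(E)$ is independent of the choices, and it comes from a class $\kappa_m\in H^k(B\mathcal G)$.*

*Proof.* Changing $\omega$ by $d\eta$ multiplies the cocycle by $e^{\langle d\eta\rangle}=e^{-[D,\langle\eta\rangle]}$. This operator is chain homotopic to the identity.

If we change $\delta_E$ by $d\lambda$, we may change $\omega$ by $\lambda$. By Lemma 5.3.1, $e^{\langle\lambda\rangle}$ is an isomorphism between the two local complexes. It is the identity on the terms indexed by triangulations, so it commutes with $\int$.

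All choices pull back along maps of bases, so the construction is natural. Applying it over $K\times I$ gives independence of $f$.

For an arbitrary finite simplicial base, apply the construction to the $k$-skeleton. This gives a functional on $k$-cycles. The bundle is trivial over each $(k+1)$-simplex, so by naturality the functional vanishes on boundaries. We obtain a natural class for all finite complexes, and hence a linear functional on $H_k(B\mathcal G)$. ∎

## 6 Showing $F(k,m)$ is Nontrivial

Fix $m,m'\ge1$. Extend the bundle of Section 3.3, constructed with $m$, trivially over $M\setminus U$ to obtain a bundle $E\to B$. We will compute $\langle\kappa_{m'}(E),[B]\rangle$.

### 6.1 A branched model

Let $Y=M\cup\bigcup_V\widehat V$ and $\widehat U=U\cup\bigcup_V\widehat V$, where $\widehat V$ is glued along $V$. A point in the interior of $V'$ has a parameter in $B_V$. We declare two points of $Y$ compatible unless they lie in the interior of the same $V'$ and have different parameters.

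Locally, $Y^{[r]}$ is a product of a Euclidean space and cones on finite complexes. Its dimension is at most $4r+k$, since each block of type II contributes at most one parameter.

Each block lifts to the contractible space $\widetilde U$. Extending these lifts over the $\widehat V$ gives a retraction $f\colon Y\to M$ with $f(\widehat U)=U$. So $Y$ and $\widehat U$ are systems, and (5.2) applies to $Y$.

The natural map $q\colon E\to Y$ is injective on fibres and preserves compatibility. On each fibre $fq$ is the identity outside $U$, so $fq$ is a valid choice in Section 5.4(1).

**Lemma 6.1.1.** *There is a class $\tau\in H^4(Y^{[2]},Y^{[2]}\setminus\Delta)$ that pulls back to the fibrewise Thom class of $E$. Its restriction to $H^4(\widehat V^{[2]})$ is zero for every block.*

*Proof.* Cover $Y$ by two open sets. Let $Y_1$ be the union of the interiors of the $V'$. It carries a fibrewise Thom class. Let $Y_0$ be the complement of the blocks together with inner collars on which the bundles $V'$ are trivial.

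Forgetting parameters gives a map $Y_0\to M$ that separates distinct compatible points. So the Thom class of $M$ pulls back to $Y_0$. The two classes agree on the overlap, and Mayer–Vietoris gives $\tau$.

For the second claim write $\partial=\partial V$, and use the notation of Lemma 3.2.1. Let $V'^{[2]}$ be the fibre square of $V'\to B_V$. The homology of each fibre comes from $\partial^2$, so
$$H_*(B_V)\otimes H\otimes H\longrightarrow H_*(V'^{[2]})\cong H_*(B_V)\otimes(H/\Lambda)^{\otimes2}$$
is onto. It factors through both $V'\times\partial$ and $\partial\times V'$. By Lemma 3.2.1 and a count of dimensions, its kernel is $H_*(B_V)\otimes(\Lambda\otimes H+H\otimes\Lambda)$.

The space $\widehat V^{[2]}$ is the pushout of $V'^{[2]}\leftarrow B_V\times\partial^2\to\partial^2$. Mayer–Vietoris therefore gives an exact sequence
$$H_*(\partial^2)\to H_*(\widehat V^{[2]})\to\widetilde H_*(B_V)\otimes(\Lambda\otimes H+H\otimes\Lambda)\to0,$$
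in which the second map lowers degree by one. There are corresponding sequences for $\widehat V\times\partial$ and $\partial\times\widehat V$, ending in the two summands. So these two subspaces generate $H_*(\widehat V^{[2]})$.

Each of them can be pushed off the diagonal in $Y^{[2]}$, by moving the coordinate in $\partial$ out of the block. So $\tau$ vanishes on both. ∎

Let $\delta_Y$ be a kernel on $P(Y)$ that is supported on $\Delta$ and represents $\tau$.

### 6.2 Kernels and linking numbers

Let $\widetilde Y=f^*\widetilde M$. It is $\widetilde M$ with a copy of $\widehat V$ attached along every lift of every block. Put
$$P^+=(\widetilde Y\times\widetilde Y)/\pi.$$
This covers $Y\times Y$ and contains $P(Y)$ as a closed subspace. Let $Z\subset P^+$ be the compact set of pairs that are equal or lie in the same lifted $\widehat V$. A neighbourhood of $Z$ embeds in $Y\times Y$.

Now $Y\times Y$ is the union of the closed sets $Y^{[2]}$ and $\bigsqcup_V\widehat V^2$, which meet in $\bigsqcup_V\widehat V^{[2]}$. By Lemma 6.1.1 and Mayer–Vietoris, we can glue $\tau$ on the first set to zero on the second. This gives a closed invariant 4-form $\delta^+$ on $P^+$ with the following properties:

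- it is supported in $Z$;
- it is exact on each $\widehat V^2\subset Z$;
- on $P(Y)$ it equals $\delta_Y+d\lambda$, for a kernel $\lambda$ supported in $Z$.

**Lemma 6.2.1.** *The class $\epsilon=[\delta^+-f^*\delta_M]\in H^4_c(P^+)$ is zero.*

*Proof.* It restricts to zero on $P(M)$. Let $P_1\subset P^+$ be the closed set of pairs with at least one coordinate in $\widetilde M$. Then $P_1\setminus P(M)$ is a disjoint union of copies of $(\widehat V\setminus V)\times\widetilde M$.

The group $H^*_c(\widetilde M)$ is concentrated in degree 4. So by Lemma 3.2.1 these copies have no compactly supported cohomology below degree 6. Hence $\epsilon$ vanishes on $P_1$, and comes from
$$H^4_c(P^+\setminus P_1)=\bigoplus H^2(\widehat V,V)\otimes H^2(\widehat W,W).$$
The sum is over $\pi$-orbits of ordered pairs of lifted blocks.

By Lemma 3.2.1, each summand injects into $H^4(\widehat V\times\widehat W)$, and the sets $\widehat V\times\widehat W$ are disjoint. So it suffices to show that $\epsilon$ vanishes on each of them. There $\delta^+$ is zero if the lifted blocks are distinct, and exact if they are equal. The form $f^*\delta_M$ is exact, because the map to $P(M)$ factors through the contractible space $\widetilde M\times\widetilde M$. ∎

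Choose a compactly supported invariant form $\omega^+$ with $d\omega^+=\delta^+-f^*\delta_M$. Put
$$\omega=\omega^+|_{P(Y)}-\lambda.$$
Then $d\omega=\delta_Y-f^*\delta_M$. So $q^*\delta_Y$ and $q^*\omega$ are valid choices for $E$ in Section 5.4.

The group $H^4_c(P(U))$ is a cohomology group of $U^2\simeq T^2$ with local coefficients, so it vanishes. Choose a kernel $\omega_U$ on $P(U)$ with $d\omega_U=\delta_M$. On the part of $P^+$ over $\widehat U\times\widehat U$ put
$$\psi=\omega^++f^*\omega_U,\qquad\text{so that}\qquad d\psi=\delta^+.$$

**Lemma 6.2.2.** *Let $\widehat V$ and $\widehat W$ be distinct lifted blocks. Then $\psi$ is closed on $\widehat V\times\widehat W$, and its class is*
$$\sum\pm\,\xi_\ell\times\xi_{\ell'}.$$
*The sum is over the lifted Hopf links with one leaf $\ell$ in $V$ and the other leaf $\ell'$ in $W$. Each $\xi_\ell$ extends the class dual to the leaf $\ell$.*

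*Proof.* The form $\delta^+$ vanishes on pairs with exactly one coordinate in $\widehat W$. So $\psi$ is closed on $\widehat V\times\widehat W$. By symmetry it suffices to compute the Künneth components of bidegree $(0,3)$ and $(1,2)$.

Let $\beta$ be a 3-cycle in $\widehat W$. Join a point $p\in V$ to a distant point $p'$ by a path in the preimage of $U$ that avoids $W$. This is possible because the components of that preimage are noncompact, and $W$ is a neighbourhood of a 2-complex. Since $\psi$ has compact support in $P^+$, it vanishes on $p'\times\beta$. By Stokes' formula its integral over $p\times\beta$ is zero as well.

By Lemma 3.2.1, the circle leaves form a basis of $H_1(\widehat V)$. Let $\ell$ be one of them, and let $D_\ell$ be its spanning disc. For a 2-cycle $\beta$ in $\widehat W$,
$$\int_{\ell\times\beta}\psi=\pm\int_{D_\ell\times\beta}\delta^+.$$
The right side is zero unless $D_\ell$ meets $W$, that is, unless $W$ contains the partner $\ell'$ of $\ell$. In that case it defines a class in $H^2(\widehat W)$. On cycles in $W$ this class is the intersection number with $D_\ell$. So, up to sign, it extends the class dual to $\ell'$. ∎

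### 6.3 The count

**Proposition 6.3.1.** *The number $\langle\kappa_{m'},[F(k,m)]\rangle$ is $\pm1$ if $m'=m$, and is $0$ if $m$ does not divide $m'$.*

*Proof.* By Proposition 4.0.2 this number is $\langle\kappa_{m'}(E),[B]\rangle$. Put $\widehat\Phi=e^{\langle\omega\rangle}f^*\Phi\in\mathcal C^0(Y)$, using the decorations that belong to $m'$.

*Step 1: each block contains one point.* By (5.2), the class of $\widehat\Phi$ in $\mathcal C_{\rm loc}(Y)$ is represented by closed forms $\Psi_T$ indexed by triangulations. Hence
$$\langle\kappa_{m'}(E),[B]\rangle=\sum_T\big\langle\Psi_T,\,q_*[E^{[R(T)]}]\big\rangle,$$
where $[E^{[R(T)]}]$ is the fundamental cycle over $[B]$.

The pushforward has the top dimension $9k$, so it is determined by its local degrees at generic configurations. It has no contribution where a block of type II is empty, since those configurations have lower dimension. Where a block of type I is empty, the two values of its parameter cancel.

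There are $2k$ points and $2k$ blocks, so each block contains exactly one point. Thus
$$q_*[E^{[R(T)]}]=\sum_b\pm\prod_{r\in R(T)}[\widehat{b(r)}],$$
where $b$ runs over the bijections from $R(T)$ to the set of blocks.

On $\prod_r\widehat{b(r)}\subset\Delta_T$, all the terms $(\delta_Y)_e\xi$ vanish. For an arc between two regions, this is because the blocks are disjoint. For an arc with both legs on one region, it follows from Lemma 5.1.2. So restriction to this product is a chain map, and we may replace $\Psi_T$ by $\widehat\Phi_T$. The chain map factors through $\mathcal C(\widehat U)$.

*Step 2: replacing $\Phi$ by a product of kernels.* By (5.1), $e^{\langle\omega_U\rangle}1$ is a cocycle in $\mathcal C(U)$. By Proposition 5.2.2 it is cohomologous to $\Phi|_U$. So on $\widehat U$ the cocycle $\widehat\Phi$ is cohomologous to $e^{\langle\psi-\lambda\rangle}1$.

The $T$-component of this cocycle is, up to sign, a sum of products $\prod_{e\in T}(\psi-\lambda)(\gamma_e)$. The sum runs over the choices of paths $\gamma_e$ for which the glued map $\Sigma\to M$ is homotopic to $\rho$.

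Each $\gamma_e$ joins distinct lifted blocks. This is clear for an arc between two regions, and follows from Lemma 5.1.2 for the other arcs. So $\lambda$ does not contribute, and Lemma 6.2.2 computes every factor.

*Step 3: the dual graph is the necklace.* Expand the product by Lemma 6.2.2. A term assigns to each arc of $T$ an edge of $\Gamma$ joining the blocks at its two legs. Each block then receives three classes dual to leaves.

In a block of type I their degrees must add up to 4. So two of them have degree 1, and these are distinct because classes of degree 1 square to zero. Thus all three leaves are used, once each.

Every edge of $\Gamma$ ends at a block of type I. So a nonzero term is an isomorphism from the dual graph of $T$ to $\Gamma$. By Lemma 3.2.2, each such term equals $\pm1$.

Such an isomorphism turns $\partial_1,\dots,\partial_n$ into closed walks $c_1',\dots,c_n'$ in $\Gamma$, which together traverse each oriented edge once. The term occurs exactly when the map $\Sigma\to\Gamma\to M$ is homotopic to $\rho$. Distinct powers of $g$ are not conjugate, by malnormality. So the condition is that each $c_i'$ has winding number $m'a_i$.

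All winding numbers in $\Gamma$ are divisible by $m$, and $a_1=1$. So there are no terms unless $m$ divides $m'$.

*Step 4: there is one term when $m'=m$.* Write $[c_i']=\sum_{l<n}u_l[c_l]$, and put $u_n=0$. The coefficient of an edge in $[c_i']$ is $0$ or $\pm1$, and it is the difference of the numbers $u_l$ on the two adjacent faces. Hence $|u_l|\le n-1$ for all $l$.

Under this bound, the sum $\sum u_l(2n)^{l-1}$ determines the $u_l$. So $[c_i']=[c_i]$, and $c_i'$ traverses all the oriented edges of $c_i$. These account for all oriented edges, so $c_i'=c_i$.

The walks determine the thickening of $\Gamma$ to a surface with numbered boundary circles. So they determine $T$ and the isomorphism up to symmetry, and $T$ has no automorphisms by Proposition 2.2.2. The planar drawing of $\Gamma$ does give a term. Hence there is exactly one. ∎

### 6.4 Proofs of the main theorems

*Proof of Theorem 1.0.3.* By Lemma 2.4.1 we may assume $M$ is closed. Put $k=j+1$. By Proposition 6.3.1, the matrix $\langle\kappa_{m'},[F(k,m)]\rangle$ is triangular with diagonal entries $\pm1$. So the classes $[F(k,m)]$, for $m\ge1$, are linearly independent in $H_k(B\mathcal G)$.

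By Proposition 4.0.2, nonzero multiples of these classes come from elements of $\pi_j\mathsf{Diff}_\partial(U)$. This group is abelian, also for $j=0$, since $B\mathsf{Diff}_\partial(U)$ is an H-space. The elements therefore generate a free abelian group of infinite rank that injects into $\pi_j\mathcal G$.

The group $\mathcal G$ is a union of path components of $\mathsf{Homeo}(M)$, so $\pi_j\mathcal G$ injects into $\pi_j\mathsf{Homeo}(M)$. If $M$ is smooth, we embed $U$ smoothly, and the map then factors through $\pi_j\mathsf{Diff}_\partial(M)$. ∎

*Proof of Theorem 1.0.4.* The exterior of the standard $D^2\subset D^4$ is $U$, and the space $\Omega^2SO(2)$ of normal framings is contractible. So isotopy extension gives an exact sequence
$$\pi_j\mathsf{Emb}_\partial(D^2,D^4)\to\pi_{j-1}\mathsf{Diff}_\partial(U)\to\pi_{j-1}\mathsf{Diff}_\partial(D^4).$$

The inclusion of a small ball in $U$ splits the second map. Classes supported in that ball die in $\pi_{j-1}\mathsf{Homeo}_\partial(U)$, by the Alexander trick. So the kernel of the second map has the same image in $\pi_{j-1}\mathsf{Homeo}_\partial(U)$ as the whole group. That image has infinite rank by Theorem 1.0.3. The group $\pi_j\mathsf{Emb}_\partial(D^2,D^4)$ is abelian, since the embedding space is an H-space, so it has infinite rank too.

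Finally, $\mathsf{Emb}_\partial(D^2,D^4)$ is the homotopy fibre of the map from $\mathsf{Emb}(S^2,S^4)$ to the Stiefel manifold $SO(5)/SO(2)$ that records the 1-jet at a point. The homotopy groups of this manifold are finitely generated. So $\pi_j\mathsf{Emb}(S^2,S^4)$ has infinite rank as well. ∎

## 7 Future Goals

### 7.1 Larger centralizers

Theorem 1.0.3 does not cover all aspherical 4-manifolds. It excludes $T^4$ and products of two closed aspherical surfaces, for example. In these cases the estimate of Lemma 5.1.2 fails, because regions with few legs carry too much cohomology. We expect the conclusion to hold for them, but we have not proved it.

### 7.2 Other graphs

We have used only necklaces, and only surfaces of genus zero. It would be interesting to know how much of $\pi_*\mathsf{Homeo}_\partial(U)\otimes\mathbb Q$ is detected once other graphs and surfaces of higher genus are allowed.
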